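# No Bose–Einstein condensation or superconducting long-range order in three dimensions in a uniform magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, at every positive temperature, a nonzero uniform magnetic field excludes off-diagonal long-range order of interacting charged particles in three-dimensional space. The result covers bosons, fermions and mixtures, with short-range or point Coulomb forces. No assumption is made on the phase, so vortex lattices and crystals are included. For short-range forces in the grand canonical ensemble, charged correlations decay at least as a power of the distance, with exponent proportional to the temperature.

## 1. The problem and previous results

Schafroth [1] showed in 1955 that the *ideal* charged Bose gas does not condense in a uniform magnetic field. With interactions, mean-field theory predicts the opposite: Abrikosov's vortex lattice has a macroscopically occupied state. Does this order survive in the exact Gibbs state? The same question arises for Cooper pairs and for rotating neutral gases.

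The best previous results are the following.

- Sewell [2] and Nieh, Su and Zhao [3] showed that a translation-covariant condensate is incompatible with a uniform field. This does not exclude a vortex lattice, which breaks translation invariance; see [4].
- Maki and Takayama [5], Moore [6], and Gifford and Baym [7] predicted from harmonic fluctuation theory that the vortex lattice loses phase coherence. For a prescribed field, Moore identified three as the lower critical dimension. These arguments are not rigorous, and the loss of order was disputed in [8] using a different definition of the phase.
- Hohenberg's theorem [9] and the decay bounds of McBryan–Spencer [10] and Koma–Tasaki [11] require dimension at most two.
- Kapustin–Spodyneiko [12] and Feistl–Schraven–Warzel [13] exclude breaking of the charge symmetry up to dimension four when the dipole moment is conserved. Our Hamiltonians conserve no component of it. Projection to a Landau level restores only the two transverse components [14].

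At zero field, condensation of dilute hard spheres at positive temperature has recently been announced [15]. To my knowledge, the question in a nonzero field has remained open for interacting continuum systems. We answer it in the negative.

**The idea.** Tada and Koma [16] apply a complex gauge transformation $f$ to lattice electrons and cancel $\nabla f$ by shifting a fluctuating gauge field. Only a cost $(\Delta f)^2$ remains, which raises the critical dimension.

Here there is no fluctuating field to shift. In a uniform field, however, *displacing the particles* changes the vector potential they see, and a suitable displacement cancels the two transverse components of $\nabla f$. The remaining cost scales like $(\partial_3f)^2+|\nabla_\perp^2f|^2$, which is marginal in three dimensions. Since particles cannot be displaced by imaginary amounts, we complexify a polynomial interpolation between real transformations.

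## 2. Results

Let $\Lambda=(0,L)^2\times(0,L_3)$ have integer sides, with $L\ge2$, and tile it by unit cubes $\Delta$. Except in Theorem 2(b), $L_3=L$. Write $x=(x_\perp,x_3)$.

There are finitely many species $a$, each bosonic or fermionic, with masses $m_a>0$ and charges $q_a\in\mathbb Z$. Spin components count as species. Fix $B\ne0$ and put
$$A(x)=\tfrac B2(-x_2,x_1,0),\qquad \pi_a=-i\nabla-q_aA .$$
The Hamiltonian is the Dirichlet quadratic form
$$H=\sum_i\Big(\frac{\pi_i^2}{2m_i}+U_i(x_i)\Big)+\mathcal V .$$
We assume $|\nabla_\perp^jU_a|\le C_0L^{-j}$ for $j=0,1,2$. This allows chemical potentials, Zeeman energies, smooth traps $U(x/L)$, and any bounded function of $x_3$. The interaction $\mathcal V$ is of one of two types.

**(S) Short range.** $\mathcal V=\sum_{i<j}V_{a_ia_j}(x_i-x_j)$, where $V_{aa'}(z)=V_{a'a}(-z)$ is $C^2$ away from $0$. For some $p\ge0$ and $c_0>0$, with $v(z)=|z|^{-p}(1+|z|)^{p-6}$, we require
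$$|V|+|z||\nabla V|+|z|^2|\nabla^2V|\le C_0v,\qquad \mathcal V\ge c_0\sum_{i<j}v(x_i-x_j)-C_0N \tag{1}$$
for all configurations of any number $N$ of particles. Examples are the Lennard-Jones potential ($p=12$) and all superstable $C^2$ potentials of finite range ($p=0$); see [17].

**(C) Coulomb.** All $q_a\ne0$, and every negatively charged species is fermionic. $\mathcal V$ is the Coulomb energy of the point charges together with a uniform background on $\Lambda$, whose density $b$ makes the system neutral. This includes electrons with dynamical nuclei ($b=0$), the electron gas, and the charged Bose gas.

Let $\langle\cdot\rangle$ be the Gibbs state at inverse temperature $\beta\ge\beta_0$, where $\beta_0>0$ is arbitrary. It is either *grand canonical*, on the whole Fock space, or *canonical*, with fixed particle numbers of total $N\le C_0L^3$. Constants $c,C>0$ depend only on the species, $B,p,c_0,C_0,\beta_0$.

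Let $\psi_a$ denote the annihilation operators. Consider an operator of either of the forms
$$O=\psi_a(\phi),\quad q_a\neq0,\qquad\text{or}\qquad O=\iint\overline{\phi(x,x')}\,\psi_{a'}(x')\psi_a(x)\,dx\,dx', \tag{2}$$
with $\|\phi\|_2=1$. In the second form $a,a'$ are fermionic, $q_a\ne0$ and $q_a+q_{a'}\ne0$. Bose–Einstein condensation (Penrose–Onsager) and superconducting off-diagonal long-range order (Yang) mean that $\sup_\phi\langle O^*O\rangle$ is of order $L^3$ [18].

**Theorem 1 (no long-range order).** *Uniformly in $\phi$,*
$$\frac{\langle O^*O\rangle}{L^3}\le\begin{cases}CL^{-c/\beta}&\text{under (S), grand canonical},\\[2pt] C(\beta/\log L)^{1/18}&\text{under (S) or (C), canonical}.\end{cases}$$

This follows from decay estimates. Let $\mathfrak A(D)$ be the von Neumann algebra generated by the fields supported in $D\cap\Lambda$, using Weyl operators for bosons. An operator $X$ *has charge $q$* if $e^{itQ}Xe^{-itQ}=e^{itq}X$, where $Q$ is the total charge. Define
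$$\rho(x)=(|x_\perp|^4+x_3^2)^{1/4},\qquad P_r(y)=\{x:\rho(x-y)<r\},$$
and note that $|P_r|$ is proportional to $r^4$. For an integer $q\neq0$, let
$$\kappa_q(y;r,R)=\sup|\langle XY\rangle| .$$
The supremum is over $X\in\mathfrak A(P_r(y))$ of charge $q$ and $Y\in\mathfrak A(P_R(y)^c)$, both of norm at most one.

**Theorem 2 (decay).** *Assume (S) and the grand canonical ensemble.*

*(a) If $1\le r\le R$ and $\overline{P_R(y)}\subset\Lambda$, then*
$$\kappa_q(y;r,R)\le C(r/R)^{c/\beta}.$$
*If $q_a\ne0$, and $\phi,\phi'$ are normalized and supported in unit cubes at distance $d\ge1$, the first at distance at least $d$ from $\partial\Lambda$, then $|\langle\psi_a(\phi)^*\psi_a(\phi')\rangle|\le Cd^{-c/\beta}$.*

*(b) (Films.) Let $L_3$ be arbitrary and $D_R=\{x:|x_\perp-y_\perp|<R\}$. Suppose $R\ge1$ and the closed base of $D_R$ lies in $(0,L)^2$. For $X\in\mathfrak A(D_{R/2})$ of nonzero charge and $Y\in\mathfrak A(D_R^c)$,*
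$$|\langle XY\rangle|\le C\|X\|\|Y\|\exp\big(-cR^{2/3}/(\beta L_3)\big).$$

Thus a film in a perpendicular field does not even have algebraic phase order.

**Theorem 3 (averaged decay).** *Assume (S) or (C) and the canonical ensemble. For $r\ge1$ and $R\ge2r$,*
$$\sum_y\kappa_q(y;r,R)^2\le \frac{C\beta L^3}{\log(R/r)},$$
*where the sum is over $y\in\mathbb Z^3$ with $\operatorname{dist}(P_R(y),\Lambda^c)\ge2$.*

**Scope.** The field is prescribed, as in Schafroth's model and in Moore's limit of infinite Ginzburg ratio. Screening by a dynamical magnetic field, hard cores, and fixed transverse pinning potentials in the bulk are not covered. The exponents are not optimized.

**Notation.** For a weight $w\ge0$ put
$$N_w=\sum_iw(x_i),\qquad T_w=\sum_i\pi_i\cdot w(x_i)\pi_i,\qquad I_w=\sum_{i\ne j}w(x_i)v(x_i-x_j),$$
$$W_w=N_w+T_w+I_w,\qquad \|w\|=\sum_{\Delta\subset\Lambda}\sup_\Delta w .$$
Write $T=T_1$, and let $N_\Delta$ be the number of particles in $\Delta$. Then
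$$N_\Delta^2\le C(N_{1_\Delta}+I_{1_\Delta}). \tag{3}$$
Under (S) we have $cW_1-CN\le H\le CW_1$. By (3), also $H\ge cW_1-C_\Lambda$, where only $C_\Lambda$ depends on $\Lambda$. Hence $H$ is closed on the Dirichlet form domain of $W_1$, and $e^{-\beta H}$ is trace class.

## 3. The compensated gauge transformation

A *scale* is a pair $(\ell,\Sigma)$ such that:

- $\ell:\mathbb R^3\to[1,\infty)$ is 2-Lipschitz;
- $\Sigma$ is closed, $\ell\le L$ on $\Sigma$, and the horizontal projection of $\Sigma$ is a compact subset of $(0,L)^2$.

Put $w=\ell^{-4}1_\Sigma$. A smooth real function $f$ is *$\varepsilon$-admissible* if
$$|\nabla_\perp^j\partial_3^kf|\le\varepsilon\,\ell^{-j-2k}1_\Sigma\qquad(1\le j+k\le3).$$
Let $\Phi_t$ be the flow of the divergence-free field
$$u=B^{-1}(\partial_2f,-\partial_1f,0),$$
and write $\Phi=\Phi_1$. The flow preserves volume, $x_3$, $\Lambda$ and $\Sigma$. For species $a$ define the unitary
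$$S\phi=e^{-iq_a\vartheta}\,\phi\circ\Phi,\qquad \vartheta=\int_0^1(f+A\cdot u)\circ\Phi_t\,dt .$$
In each horizontal plane this is the Kostant–Souriau lift of a Hamiltonian flow. Let $\hat S$ be its second quantization, and put $H^f=\hat S^*H\hat S$.

If $f$ equals a constant $t$ near $D$, then $S=e^{-iq_at}$ on $L^2(D)$. Therefore
$$\hat SX\hat S^*=e^{-itQ}Xe^{itQ}\qquad(X\in\mathfrak A(D)). \tag{4}$$

**Lemma 4.** *Assume (S). There is $\varepsilon_0>0$ such that, for $\varepsilon$-admissible $f$ with $\varepsilon\le\varepsilon_0$, the unitary $\hat S$ preserves the form domain and*
$$H^f=H+J(f)+\mathcal E(f),$$
*where $J$ is linear in $f$ and*
$$\pm J(f)\le C\varepsilon W_1,\qquad \pm\mathcal E(f)\le C\varepsilon^2W_w,\qquad W_w\le C\hat S^*W_w\hat S .$$
*More precisely, $\mathcal E(f)$ consists of a one-body quadratic form in $(\pi\phi,\phi)$ with coefficients $O(\varepsilon^2w(x))$, and a pair potential of size $O\big(\varepsilon^2(w(x)+w(y))v(x-y)\big)$. The one-body statements also hold under (C).*

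**Proof.** We have $|\nabla^ju|\le C\varepsilon\ell^{-1-j}1_\Sigma$ for $j=0,1,2$. For $|t|\le1$, points move by at most $C\varepsilon$, so $w\circ\Phi_t$ is comparable to $w$.

*Kinetic energy.* Regard $A$ as a one-form. The choice of $u$ gives $\iota_udA=df-\partial_3f\,dx_3$. By Cartan's formula,
$$\Phi^*A-A-d\vartheta=-g\,dx_3,\qquad g=\int_0^1(\partial_3f)\circ\Phi_t\,dt .$$
This is the cancellation of $\nabla_\perp f$. Consequently
$$\pi_aS\phi=e^{-iq_a\vartheta}\big[D\Phi^{T}(\pi_a\phi)\circ\Phi-q_ag\,e_3\,\phi\circ\Phi\big]. \tag{5}$$
From $\partial_tD\Phi_t=Du(\Phi_t)D\Phi_t$ and the bounds on $u$ and $f$,
$$D\Phi\circ\Phi^{-1}=1+Du+O(\varepsilon^2w),\qquad g\circ\Phi^{-1}=\partial_3f+O(\varepsilon^2w).$$
Also $|Du|+|\partial_3f|\le C\varepsilon\sqrt w$. Squaring (5) and changing variables gives the required expansion.

*External potential.* It becomes $U\circ\Phi_{-1}$. Put $\dot u=(u\cdot\nabla)u$, so that $|\nabla^j\dot u|\le C\varepsilon^2\ell^{-3-j}1_\Sigma$ for $j=0,1$. Then
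$$|\partial_t^2(U\circ\Phi_{-t})|\le C\varepsilon^2(\ell^{-2}L^{-2}+\ell^{-3}L^{-1})1_\Sigma\le C\varepsilon^2w .$$

*Interaction.* Let $\omega=\max(w(x),w(y))$. We claim
$$|u(x)-u(y)|\le C\varepsilon\sqrt\omega\,|x-y|,\qquad|\dot u(x)-\dot u(y)|\le C\varepsilon^2\omega|x-y| .$$
We may assume $\omega=w(x)>0$. If $|x-y|\le\ell(x)/4$, then $\ell\ge\ell(x)/2$ on the segment, and the mean value theorem applies. Otherwise $1\le4\omega^{1/4}|x-y|$, and we use $|u|\le C\varepsilon\omega^{1/4}$ and $|\dot u|\le C\varepsilon^2\omega^{3/4}$ at both points.

Thus $z(t)=\Phi_{-t}x-\Phi_{-t}y$ satisfies $|z'|\le C\varepsilon\sqrt\omega|z|$ and $|z''|\le C\varepsilon^2\omega|z|$. In particular $|z(t)|$ is comparable to $|x-y|$. By (1),
$$|\partial_t^jV(z(t))|\le C\varepsilon^j\omega^{j/2}v(x-y)\qquad(j=1,2).$$
Taylor's formula gives the expansion, and its first-order term is linear in $f$.

Finally, (5) and the comparability of weights and distances show that $\hat S^*W_w\hat S$ is comparable to $W_w$. The same holds for $W_1$, so the form domain is preserved. ∎

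## 4. A local energy bound

Path-integral weights are not positive in a magnetic field. We control local energies instead with an energy–entropy balance inequality of the type in [19].

**Lemma 5.** *Assume (S). There is $\delta_0>0$ such that, for $0\le\delta\le\delta_0$ and measurable $0\le w\le1$, the Fock space traces satisfy*
$$\operatorname{Tr}e^{-\beta(H-\delta W_w)}\le e^{C\beta\delta\|w\|}\operatorname{Tr}e^{-\beta H}.$$
*Moreover $\langle W_{1_\Delta}\rangle\le C$ for every $\Delta$ in the grand canonical state.*

**Proof.** Let $\langle\cdot\rangle'$ be the grand canonical state of $H'=H-\delta W_w$. By the Gibbs variational principle, the logarithm of the ratio of the traces is at most $\beta\delta\langle W_w\rangle'$. It therefore suffices to prove $\langle W_{1_\Delta}\rangle'\le C$.

For small $\delta_0$, the form $H'$ has kinetic coefficients $k_a=1/(2m_a)-\delta w\in[c,C]$ and bounded external potentials $U'$. Its pair potentials satisfy $V'\ge V-2\delta v$.

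*Step 1: a weight.* Take a real $g\in C_c^\infty((-1,1)^3)$ whose integer translates satisfy $\sum_yg_y^2=1$. Fix $x_0\in\Delta$ and $\nu\in(0,1]$, and set
$$\theta_0(y)=(1+\nu|y-x_0|)^{-4},\qquad\theta=\sum_{y\in\mathbb Z^3}\theta_0(y)g_y^2 .$$
Then $|\nabla\theta|\le C\theta$ and $\theta(x)/\theta(x')\le(1+\nu(|x-x'|+4))^4$. Hence
$$|\theta(x)-\theta(x')|\le C\nu(1+|x-x'|)^2\sqrt{\theta(x)\theta(x')} . \tag{6}$$
Write $\theta_i=\theta(x_i)$ and $\theta_{\Delta'}=\sup_{\Delta'}\theta$. By (3),
$$\sum_{\Delta'}\theta_{\Delta'}N_{\Delta'}^2\le C(N_\theta+I_\theta). \tag{7}$$

Apply the stability inequality in (1) to the particles with $\theta_i>t$, and integrate over $t>0$. This gives
$$\sum_{i<j}\min(\theta_i,\theta_j)(V_{ij}-c_0v_{ij})\ge-C_0N_\theta .$$
Since $\theta_i+\theta_j=2\min(\theta_i,\theta_j)+|\theta_i-\theta_j|$, we get
$$\sum_{i\ne j}\theta_iV_{ij}\ge c_0I_\theta-2C_0N_\theta-C\sum_{i<j}|\theta_i-\theta_j|v_{ij}.$$
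The last sum is at most $C\nu(N_\theta+I_\theta)$. For pairs at distance at most one this follows directly from (6). For the other pairs, group particles by cubes and use (6), $2\sqrt{\theta\theta'}NN'\le\theta N^2+\theta'N'^2$, the summability of $(1+|z|)^{-4}$, and (7).

Fix $\nu$ and $\delta_0$ small. Then
$$\sum_{i\ne j}\theta_iV'_{ij}\ge\tfrac12c_0I_\theta-CN_\theta . \tag{8}$$

*Step 2: removing a particle.* Let $\Psi_m$ be an eigenbasis of $H'$ with definite particle numbers, energies $E_m$ and Gibbs weights $p_m$. For $\psi=\psi_a(h)$ with $\|h\|\le1$, put
$$\mathcal D(h)=\sum_mp_m\big(E_m\|\psi\Psi_m\|^2-H'[\psi\Psi_m]\big)=\sum_{m,l}p_m(E_m-E_l)|(\Psi_l,\psi\Psi_m)|^2 .$$
Here $H'[\cdot]$ is the quadratic form. The vector $\psi\Psi_m$ lies in its domain by Cauchy–Schwarz. Use $x\le t+\beta^{-1}e^{\beta(x-t)}$, $p_me^{\beta(E_m-E_l)}=p_l$, and $\psi\psi^*\le1+\psi^*\psi$. For every $t\ge0$ this gives
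$$\mathcal D(h)\le(t+\beta_0^{-1})\langle\psi^*\psi\rangle'+\beta_0^{-1}e^{-\beta_0t}. \tag{9}$$

Let $\varphi_{a,y,n}$ be an orthonormal Dirichlet eigenbasis of $\pi_a^2$ on $y+(-1,1)^3$. Its eigenvalues $e_{a,n}$ are independent of $y$ by gauge covariance. Put $h_{a,y,n}=1_\Lambda g_y\varphi_{a,y,n}$. For $\phi\in H_0^1(\Lambda)$, Parseval's identity gives
$$\sum_{y,n}\theta_0(y)|(h_{a,y,n},\phi)|^2=\int\theta|\phi|^2, \tag{10}$$
$$\sum_{y,n}\theta_0(y)e_{a,n}|(h_{a,y,n},\phi)|^2=\sum_y\theta_0(y)\|\pi_a(g_y\phi)\|^2\le C\int\theta\,(|\pi_a\phi|^2+|\phi|^2).$$
Sum (9) with $t=\gamma e_{a,n}$, where $\gamma>0$:
$$\sum_{a,y,n}\theta_0(y)\mathcal D(h_{a,y,n})\le C\gamma\langle W_\theta\rangle'+C\langle N_\theta\rangle'+C_\gamma . \tag{11}$$

*Step 3: evaluating the left side.* By (10), the first terms of $\mathcal D$ sum to $E_m(\Psi_m,N_\theta\Psi_m)=\operatorname{Re}H'(N_\theta\Psi_m,\Psi_m)$. The second terms give, for each particle $i$, the energy of all the other particles weighted by $\theta_i$. All sums converge, since $N\le W_1\le C(H'+C_\Lambda)$. The left side of (11) therefore equals
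$$\Big\langle\sum_i\big(\operatorname{Re}(\theta_i\,\pi_i\cdot k_i\pi_i)+\theta_iU_i'\big)+\sum_{i\ne j}\theta_iV'_{ij}\Big\rangle' .$$
By $|\nabla\theta|\le C\theta$, Cauchy–Schwarz and (8), this is at least $c\langle W_\theta\rangle'-C\langle N_\theta\rangle'$.

Choosing $\gamma$ small gives $\langle W_\theta\rangle'\le C+C\langle N_\theta\rangle'$. By (7) and the summability of $\theta_{\Delta'}$, we have $\langle N_\theta\rangle'\le C\sqrt{\langle W_\theta\rangle'}$. Hence $\langle W_\theta\rangle'\le C$. Since $\theta\ge c$ on $\Delta$, the lemma follows. ∎

## 5. The complex step and the proof of Theorem 2

We use a standard trace inequality. Let $K$ be defined by a closed sectorial form whose real part $K_0$ has a trace-class semigroup. Then
$$\|e^{-\beta K}\|_1\le\operatorname{Tr}e^{-\beta K_0}. \tag{12}$$
To prove it, let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $K_0$, and put $G(t)=\|e^{-tK}\xi_1\wedge\dots\wedge e^{-tK}\xi_m\|^2$. For $t>0$ we have $G'=-2G\sum_j\operatorname{Re}(e_j,Ke_j)$, where $(e_j)$ is an orthonormal basis of the span of the vectors $e^{-tK}\xi_j$. The min–max principle gives $G'\le-2(\lambda_1+\dots+\lambda_m)G$. Taking the $\xi_j$ to be singular vectors of $e^{-\beta K}$ shows that its singular values satisfy $\prod_{j\le m}s_j\le\prod_{j\le m}e^{-\beta\lambda_j}$ for all $m$. Weak logarithmic majorization implies weak majorization, which gives (12).

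**Proposition 6.** *Assume (S) and the grand canonical ensemble. Let $f_1,\dots,f_n$ be $\varepsilon$-admissible for one scale, with $\varepsilon$ below a small constant. Suppose their gradients have disjoint supports, and each $f_k$ equals $1$ near $D$ and $0$ near $D'$. If $X\in\mathfrak A(D)$ has charge $q\neq0$ and $Y\in\mathfrak A(D')$, then*
$$|\langle XY\rangle|\le\|X\|\|Y\|\exp\big(-n+C\beta\varepsilon^2\|w\|\big).$$

**Proof.** Normalize $\|X\|=\|Y\|=1$ and put $Z=\operatorname{Tr}e^{-\beta H}$. For $s\in\mathbb R^n$ let $f_s=\frac{\pi}{2q}\sum_ks_kf_k$. For $s\in\mathbb C^n$ with all $|s_k|<5$ define
$$H(s)=\sum_{\sigma\in\{\pm1\}^n}\ \prod_k\frac{1+\sigma_ks_k}{2}\;H^{f_\sigma},\qquad F(s)=Z^{-1}\operatorname{Tr}\big(XYe^{-\beta H(s)}\big).$$

The interpolation reproduces $H+J(f_\sigma)$ exactly, because this expression is affine in $\sigma$.

Next consider the remainder. The flows preserve each set $\operatorname{supp}\nabla f_k$. By (5), a one-body coefficient of $\mathcal E(f_\sigma)$ at a given point therefore depends on at most one $\sigma_k$. Likewise, a pair term at two given points depends on at most two. The interpolation weights of all other variables sum to one, while $\sum_{\sigma=\pm1}|1+\sigma s_k|/2\le6$. Hence interpolation increases the pointwise bounds of Lemma 4 by a factor of at most 36, *independently of $n$*. Extending $J$ complex linearly, we obtain
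$$\big|(H(s)-H-J(f_s))[\Psi]\big|\le C\varepsilon^2W_w[\Psi]. \tag{13}$$

For small $\varepsilon$, it follows that $H(s)-H$ has relative form bound at most $1/2$. So $H(s)$ is a holomorphic family of type (B), and $e^{-\beta H(s)}$ is holomorphic in operator norm [20, Chs. VII and IX].

Apply Lemma 4 to the real function $f_{\operatorname{Re}s}$, and let $\hat S$ be the corresponding unitary. Together with (13) this gives
$$\operatorname{Re}H(s)\ge H^{f_{\operatorname{Re}s}}-C\varepsilon^2W_w\ge\hat S^*(H-C'\varepsilon^2W_w)\hat S .$$
By (12) and Lemma 5,
$$|F(s)|\le Z^{-1}\|e^{-\beta H(s)}\|_1\le e^{C\beta\varepsilon^2\|w\|}. \tag{14}$$
The partial sums of the trace are holomorphic and obey the same bound. Hence $F$ is holomorphic.

At a corner $\sigma\in\{\pm1\}^n$ we have $H(\sigma)=H^{f_\sigma}$. Cyclicity of the trace and (4) give
$$F(\sigma)=\prod_k(-i\sigma_k)\,\langle XY\rangle .$$
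The residue theorem in each variable now yields
$$(-i)^n\langle XY\rangle=2^{-n}\sum_\sigma\Big(\prod_k\sigma_k\Big)F(\sigma)=\oint_{|s_1|=4}\!\!\cdots\oint_{|s_n|=4}F(s)\prod_k\frac{ds_k}{2\pi i\,(s_k^2-1)} .$$
Each integral contributes a factor of at most $4/15<e^{-1}$. Now use (14). ∎

**Proof of Theorem 2.** Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. Let $\lambda\ge1$.

(a) Take the scale
$$\ell=\max(1,\rho(\cdot-y)),\qquad\Sigma=\{r\le\rho(\cdot-y)\le R\}. \tag{15}$$
Since $|P_t|$ is proportional to $t^4$, we have $\|w\|\le C(1+\log(R/r))$. Put
$$f_k(x)=\chi\Big(\frac1\lambda\log\frac{\rho(x-y)}r-k+1\Big),\qquad1\le k\le n=\Big\lfloor\frac{\log(R/r)}\lambda\Big\rfloor .$$
Because $\rho(tx_\perp,t^2x_3)=t\rho(x)$, these functions are $C/\lambda$-admissible. Proposition 6 gives
$$\kappa_q(y;r,R)\le\exp\Big(1-\frac{\log(R/r)}\lambda+\frac{C\beta}{\lambda^2}\big(1+\log(R/r)\big)\Big).$$
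Choosing $\lambda$ to be a large constant times $\beta$ proves the first bound.

For the two-point function, replace each annihilator $\psi$, supported in a cube $\Delta$, by $\psi1_{\{N_\Delta\le K\}}$. This operator has the same charge and norm at most $\sqrt K$. Lemma 5 and (3) give $\langle N_\Delta^2\rangle\le C$. So for large $d$, Cauchy–Schwarz gives
$$|\langle\psi_a(\phi)^*\psi_a(\phi')\rangle|\le CK^{-1/2}+K\kappa_{q_a}(y;2,\sqrt d/2),$$
where $y$ is a corner of the first cube. Optimizing over $K$ proves the claim.

(b) Take $\ell\equiv R^{1/3}$, $\Sigma=\overline{D_R}\setminus D_{R/2}$, and
$$f_k(x)=\chi\Big(\frac{|x_\perp-y_\perp|-R/2}{\lambda R^{1/3}}-k+1\Big),\qquad 1\le k\le n=\Big\lfloor\frac{R^{2/3}}{2\lambda}\Big\rfloor .$$
If $n\ge1$, these functions are $C/\lambda$-admissible, and $\|w\|\le CL_3R^{2/3}$. Apply Proposition 6 with $\lambda$ a large constant times $\beta L_3$. If $n=0$, the claimed bound is trivial. ∎

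## 6. Coulomb systems and the proof of Theorem 3

Throughout this section the ensemble is canonical. Let $\delta_i$ be the distance from particle $i$ to the nearest other particle, and put $r_i=\frac14\min(\delta_i,1)$.

**Lemma 7.** *Under (S), $\langle W_1\rangle\le CL^3$. Under (C), $\langle T+\sum_ir_i^{-1}\rangle\le CL^3$ and $\langle\mathcal V\rangle\le CL^3$.*

**Proof.** *Lower bound on $H$.* Under (S) we already have $H\ge cW_1-CL^3$. Under (C), use the Fefferman–de la Llave formula [21]
$$\frac1{|x-x'|}=\frac1\pi\int_0^\infty\frac{dt}{t^5}\int dz\;1_{|x-z|<t}\,1_{|x'-z|<t}.$$
Consider a ball of radius $t$ containing $n=n_++n_-$ positive and negative particles, with total charge $Q_0$, and background charge $Q_b$. It contributes $\frac12[(Q_0+Q_b)^2-\sum q_i^2]$ to the integrand for $\mathcal V$.

Radii $t>1$ contribute at least $-CN$ in total. For $t\le1$ we have $|Q_0Q_b|\le Cnt^3$, so the terms involving $Q_b$ also contribute at least $-CN$. For the remaining terms,
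$$\tfrac12\Big(Q_0^2-\sum q_i^2\Big)\ge\tfrac n2\,1_{n\ge2}-Cn_-1_{n_+\ge1}.$$
This is clear if all charges have the same sign. Otherwise put $\bar q=\max|q_a|$, and use $Q_0^2\ge2\bar q^2Q_0-\bar q^4$, $Q_0\ge n-(\bar q+1)n_-$ and $n_-\ge1$.

Let $d(x)$ be the distance from $x$ to the nearest positive particle. Integrating over balls gives
$$\mathcal V\ge c\sum_ir_i^{-1}-C\sum_{q_i<0}d(x_i)^{-1}-CN .$$
The magnetic Lieb–Thirring inequality [22] states that the negative eigenvalues of $\gamma\pi_a^2-G$ sum to at least $-C\gamma^{-3/2}\int G_+^{5/2}$. Fix the positive particles and apply it to each negative species with $G=(d^{-1}-1)_+$. Since $\int G^{5/2}\le CN$, we get $\sum_{q_i<0}d(x_i)^{-1}\le\gamma T+C_\gamma N$. For small $\gamma$,
$$H\ge c\Big(T+\sum_ir_i^{-1}\Big)-CL^3 .$$

*Ground-state energy.* It is at most $CL^3$. As trial orbitals use smooth bumps of a fixed small radius, multiplied by $e^{iq_aA(x_0)\cdot x}$, where $x_0$ is the centre. Each has bounded kinetic energy.

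Under (S), place the bumps on a cubic lattice with separated supports. The interaction energy is then at most $CN$.

Under (C), for each species divide $\Lambda$ into boxes of equal volume and bounded aspect ratio, one per particle, and put a bump in each. The density of that species minus its mean has zero integral and bounded $L^{6/5}$ norm on each box. By the Poincaré–Sobolev inequality, its pairing with any test function $\varphi$ is at most $C\sqrt N\|\nabla\varphi\|_2$. Its Coulomb energy is therefore at most $CN$. There are no exchange terms, so neutrality bounds the expectation of $\mathcal V$ by $CN$.

*Thermal energy.* The lower bounds give $H\ge cT+N-CL^3$. The ideal-gas formula and the diamagnetic bound $\operatorname{Tr}e^{-t\pi_a^2}\le L^3(4\pi t)^{-3/2}$ then give $Z(\beta_0/2)\le e^{CL^3}$ for the partition function. By Jensen's inequality,
$$e^{\beta_0\langle H\rangle_{\beta_0}/2}\le Z(\beta_0/2)/Z(\beta_0)\le e^{CL^3}.$$
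Since $\langle H\rangle$ decreases with $\beta$, we have $\langle H\rangle\le CL^3$. The claims follow. ∎

Under (C), we smear the charges following Onsager and transport their electric field as in Leblé–Serfaty [23]. Let $\sigma_i$ be the uniform probability density on the ball $B_i=B(x_i,r_i)$. Let $E$ be the electrostatic field with $\operatorname{div}E=4\pi(\sum_iq_i\sigma_i+b1_\Lambda)$. Newton's theorem gives
$$\mathcal V=\frac1{8\pi}\int|E|^2-\sum_i\frac{3q_i^2}{5r_i}+b\sum_iq_i\int_{\Lambda\cap B_i}\Big(\frac1{|x-x_i|}-\sigma_i*\frac1{|\cdot|}\Big)dx . \tag{16}$$
The last sum is $O(N)$. By Lemma 7, $\langle\int|E|^2\rangle\le CL^3$.

**Lemma 8.** *Assume (C). Let $f$ be $\varepsilon$-admissible with $\varepsilon$ small, and suppose $\operatorname{dist}(\Sigma,\Lambda^c)\ge2$. Put $\tilde w(x)=\sup_{|x'-x|\le1}w(x')$. For every configuration $\mathbf x$ of distinct points,*
$$\mathcal V(\Phi_1\mathbf x)+\mathcal V(\Phi_{-1}\mathbf x)-2\mathcal V(\mathbf x)\le C\varepsilon^2\int\tilde w\,(1+|E|^2).$$

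**Proof.** We modify the flow so that it translates each $B_i$ rigidly. The doubled balls are disjoint. Choose smooth cutoffs $\chi_i$ supported in them, with $\chi_i=1$ on $B_i$ and $|\nabla\chi_i|\le C/r_i$. For $|t|\le1$ put
$$\Theta_t=\Phi_t+\eta_t,\qquad \eta_t(x)=\sum_i\chi_i(x)\big[(\Phi_tx_i-x_i)-(\Phi_tx-x)\big],$$
$$G_t=\int_0^1\operatorname{adj}(D\Phi_t+\xi D\eta_t)\,\eta_t\,d\xi .$$
Piola's identity and $\det D\Phi_t=1$ give $\operatorname{div}G_t=\det D\Theta_t-1$.

For $j=1,2$ we have $|\partial_t^jD\Phi_t|\le C\varepsilon^jw^{j/2}$. The mean value theorem on the doubled balls then gives
$$|\partial_t^jD\Theta_t|+|\partial_t^jG_t|\le C\varepsilon^j\tilde w^{j/2},\qquad\Theta_0=\mathrm{id},\quad G_0=0. \tag{17}$$
Thus $\Theta_t$ is a diffeomorphism, equal to the identity outside $\Lambda$, and it translates $B_i$ onto $B(\Phi_tx_i,r_i)$.

Define $E_t$ by
$$E_t\circ\Theta_t=\frac{D\Theta_t\,(E+4\pi bG_t)}{\det D\Theta_t}.$$
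Its divergence is the push-forward under $\Theta_t$ of $4\pi(\sum q_i\sigma_i+b1_\Lambda\det D\Theta_t)$. That is $4\pi$ times the charge density of the translated balls and the *original* background.

Formula (16) holds for $\Phi_t\mathbf x$ with the same radii, because the translated balls are disjoint. Its last two sums are unchanged, because every ball that moves lies inside $\Lambda$ before and after. Among fields with a given divergence, the electrostatic one has the least $L^2$ norm. Hence
$$\mathcal V(\Phi_t\mathbf x)-\mathcal V(\mathbf x)\le h(t)-h(0),\qquad h(t)=\frac1{8\pi}\int\frac{|D\Theta_t(E+4\pi bG_t)|^2}{\det D\Theta_t}.$$
By (17), $|h''|\le C\varepsilon^2\int\tilde w(1+|E|^2)$. Add the inequalities for $t=\pm1$. ∎

**Proof of Theorem 3.** We use the two-sided entropy argument of Fröhlich and Pfister [24]. Put $\lambda=\log(R/r)$. Since $\kappa_q\le1$, we may assume $\lambda$ is large. For each $y$ in the sum, take the scale (15), with weight $w_y$, and the $C/\lambda$-admissible function
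$$f_y=\frac\pi q\,\chi\Big(\frac1\lambda\log\frac{\rho(\cdot-y)}r\Big).$$

Let $\Gamma$ be the Gibbs density matrix and $\Gamma_\pm=\hat S\Gamma\hat S^*$ its transforms under $\pm f_y$. By (4), $\operatorname{Tr}\Gamma_\pm XY=-\langle XY\rangle$, so $\|\Gamma_\pm-\Gamma\|_1\ge2\kappa_q(y;r,R)$. The relative entropy of $\Gamma_\pm$ with respect to $\Gamma$ is $\beta\langle H^{\pm f_y}-H\rangle$. By Pinsker's inequality it is at least $\frac12\|\Gamma_\pm-\Gamma\|_1^2$. Therefore
$$4\kappa_q(y;r,R)^2\le\beta\langle H^{f_y}+H^{-f_y}-2H\rangle .$$

By Lemmas 4 and 8, the right side is at most $C\beta\lambda^{-2}$ times
$$\langle W_{w_y}\rangle\ \text{ under (S)},\qquad\Big\langle N_{w_y}+T_{w_y}+\int\tilde w_y(1+|E|^2)\Big\rangle\ \text{ under (C)}.$$
Finally, $\sum_y\tilde w_y\le C\lambda1_\Lambda$. Summing over $y$ and using Lemma 7 and $\langle\int|E|^2\rangle\le CL^3$ gives the bound $C\beta L^3/\lambda$. ∎

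## 7. Proof of Theorem 1

*Inputs.* In all cases,
$$\langle T\rangle+\sum_\Delta\langle N_\Delta^{4/3}\rangle\le CL^3. \tag{18}$$
Under (S) this follows from (3) and Lemma 5 or 7. Under (C), disjointness of the balls gives $\sum_{x_i\in\Delta}r_i^3\le C$. Hölder's inequality then gives $N_\Delta^{4/3}\le C\sum_{x_i\in\Delta}r_i^{-1}$, and Lemma 7 applies.

We always have $\langle O^*O\rangle\le\langle N\rangle\le CL^3$, so we may assume $L$ is large. Let $R=L^{1/8}$. Label the cubes as $\Delta_y=y+(0,1)^3\subset P_2(y)$. For the two forms in (2), respectively, put
$$k_y=\kappa_{q_a}(y;2,R)\qquad\text{and}\qquad k_y=\kappa_{q_a}(y;2,R)+\kappa_{q_a+q_{a'}}(y;R,R^2).$$
Only $O(L^{5/2})$ labels have $\operatorname{dist}(P_{R^2}(y),\Lambda^c)<2$, and $k_y\le2$ for those. Theorems 2 and 3 therefore give
$$\sum_yk_y^2\le C\zeta^2L^3, \tag{19}$$
with $\zeta=L^{-c/\beta}$ in the grand canonical case and $\zeta=(\beta/\log L)^{1/2}$ in the canonical case. Decreasing $c$ if necessary, and using the trivial bound when $\zeta>1$, we may assume $L^{-1/4}\le\zeta\le1$.

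*Truncation.* In each cube choose a Neumann eigenbasis of $\pi_a^2$. Let $\psi_\alpha$ annihilate the mode $\alpha$, which lives in $\Delta_{y_\alpha}$. Expand
$$O=\sum_\alpha G_\alpha\psi_\alpha .$$
In the one-body case $G_\alpha$ is a scalar. In the pair case $G_\alpha=\psi_{a'}(\phi_\alpha)$, which has norm $\|\phi_\alpha\|_2$. In both cases $t_\alpha=\|G_\alpha\|$ satisfies $\sum t_\alpha^2=1$.

Fix $K\ge1$, and call a mode *low* if its eigenvalue is at most $K$. Each cube has at most $CK^{3/2}$ low modes. Put $\tilde\psi_\alpha=\psi_\alpha1_{\{N_{\Delta_{y_\alpha}}\le K\}}$ for low modes and $\tilde\psi_\alpha=0$ otherwise. Then $\|\tilde\psi_\alpha\|\le\sqrt K$.

Let $\tilde O=\sum G_\alpha\tilde\psi_\alpha$ and write $|X|^2=X^*X$. The triangle inequality for $\langle|\cdot|^2\rangle^{1/2}$, Cauchy–Schwarz and (18) give
$$\langle|O-\tilde O|^2\rangle\le\sum_\alpha\langle|\psi_\alpha-\tilde\psi_\alpha|^2\rangle\le\frac{\langle T\rangle}K+\sum_\Delta\langle N_\Delta1_{\{N_\Delta>K\}}\rangle\le CK^{-1/3}L^3 . \tag{20}$$

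It remains to estimate
$$\langle\tilde O^*\tilde O\rangle=\sum_{\alpha,\alpha'}\langle\tilde\psi_\alpha^*G_\alpha^*G_{\alpha'}\tilde\psi_{\alpha'}\rangle ,$$
where from now on all sums run over low modes. Cauchy–Schwarz and (19) give
$$\sum_\alpha t_\alpha\le CK^{3/4}L^{3/2},\qquad\sum_\alpha t_\alpha k_{y_\alpha}\le C\zeta K^{3/4}L^{3/2}. \tag{21}$$

*Near terms.* These are the terms for which $\Delta_{y_{\alpha'}}$ meets $P_{R^2}(y_\alpha)$. Since $|P_{R^2}|\le CL$, each index has at most $CK^{3/2}L$ such partners. Their total is at most $CK^{5/2}L$.

*Far terms, one-body case.* Each is at most $Kt_\alpha t_{\alpha'}k_{y_\alpha}$ in absolute value. By (21) their total is at most $CK^{5/2}\zeta L^3$.

*Far terms, pair case.* First replace $\phi_{\alpha'}$ by its restriction to $P_{R^2}(y_\alpha)^c$. Each point lies in $P_{R^2}(y_\alpha)$ for at most $CK^{3/2}L$ low modes $\alpha$. So the total error is at most
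$$K\sum_{\alpha',\alpha}t_\alpha\|1_{P_{R^2}(y_\alpha)}\phi_{\alpha'}\|_2\le CK(K^{3/2}L)^{1/2}\sum_{\alpha'}t_{\alpha'}\le CK^{5/2}L^2 .$$
Next split $\phi_\alpha$ into its parts inside and outside $P_R(y_\alpha)$.

- For the inside part, $\tilde\psi_\alpha^*G_\alpha^*$ lies in $\mathfrak A(P_R(y_\alpha))$ and has charge $q_a+q_{a'}$. The other factors lie in $\mathfrak A(P_{R^2}(y_\alpha)^c)$.
- For the outside part, $\tilde\psi_\alpha^*$ lies in $\mathfrak A(P_2(y_\alpha))$ and has charge $q_a$. The other factors lie in $\mathfrak A(P_R(y_\alpha)^c)$.

Each term is therefore again at most $Kt_\alpha t_{\alpha'}k_{y_\alpha}$, and the total is at most $CK^{5/2}\zeta L^3$.

*Conclusion.* Combining these bounds with (20),
$$\langle O^*O\rangle\le CL^3\big(K^{-1/3}+K^{5/2}\zeta\big).$$
Taking $K=\zeta^{-1/3}$ gives $\langle O^*O\rangle\le CL^3\zeta^{1/9}$, which is Theorem 1. ∎

## References

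1. M. R. Schafroth, Phys. Rev. 100 (1955) 463.
2. G. L. Sewell, J. Stat. Phys. 61 (1990) 415.
3. H. T. Nieh, G. Su, B.-H. Zhao, *Off-diagonal long-range order: Meissner effect and flux quantization*, arXiv:cond-mat/9411025.
4. M. A. Rampp, J. Schmalian, *Integer and fractionalized vortex lattices and off-diagonal long-range order*, arXiv:2202.01791.
5. K. Maki, H. Takayama, Prog. Theor. Phys. 46 (1971) 1651.
6. M. A. Moore, Phys. Rev. B 39 (1989) 136; Phys. Rev. B 45 (1992) 7336.
7. S. A. Gifford, G. Baym, *Vortex lattice stability and phase coherence in three-dimensional rapidly rotating Bose condensates*, arXiv:cond-mat/0405182.
8. A. Houghton, R. A. Pelcovits, A. Sudbø, Phys. Rev. B 42 (1990) 906.
9. P. C. Hohenberg, Phys. Rev. 158 (1967) 383.
10. O. McBryan, T. Spencer, Commun. Math. Phys. 53 (1977) 299.
11. T. Koma, H. Tasaki, Phys. Rev. Lett. 68 (1992) 3248.
12. A. Kapustin, L. Spodyneiko, Phys. Rev. B 106 (2022) 245125.
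13. T. Feistl, S. Schraven, S. Warzel, *Mermin–Wagner theorems for quantum systems with multipole symmetries*, arXiv:2601.23078.
14. N. Manoj, V. Peri, J. Alicea, *Non-Fermi liquid and Weyl superconductivity from the weakly interacting 3D electron gas at high magnetic fields*, arXiv:2602.11396.
15. OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.
16. Y. Tada, T. Koma, *Decay of superconducting correlations for gauged electrons in dimensions $D\le4$*, arXiv preprint (December 2016).
17. D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin, 1969.
18. O. Penrose, L. Onsager, Phys. Rev. 104 (1956) 576; C. N. Yang, Rev. Mod. Phys. 34 (1962) 694.
19. M. Fannes, A. Verbeure, Commun. Math. Phys. 55 (1977) 125.
20. T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1976.
21. C. Fefferman, R. de la Llave, Rev. Mat. Iberoamericana 2 (1986) 119.
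22. E. H. Lieb, R. Seiringer, *The Stability of Matter in Quantum Mechanics*, Cambridge University Press, 2010, Ch. 4.
23. T. Leblé, S. Serfaty, Geom. Funct. Anal. 28 (2018) 443.
24. J. Fröhlich, C.-E. Pfister, Commun. Math. Phys. 81 (1981) 277.
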